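# Bochner–Riesz means on lattice polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp order of Bochner–Riesz summability, for all $p$, on every lattice (Veech) polygon with Dirichlet or Neumann boundary condition. It is the same as in the plane. The class includes all regular polygons and all polygons made of squares of a grid. We also prove that $L^2$-normalized eigenfunctions of frequency $\lambda$ on these polygons have $L^4$ norm $O(\lambda^\epsilon)$. An arithmetic hypothesis cannot be avoided: on a union of three squares around a vertex, the Euclidean criterion holds if and only if the sides are commensurable.

## 1. Introduction

This paper concerns the Bochner–Riesz means
$$S_\lambda^\delta(\Delta)=(1-\Delta/\lambda^2)_+^\delta,\qquad \delta\ge0,\ \lambda>0,$$
of the positive Laplacian $\Delta$. On $\mathbb R^2$, for $1\le p\le\infty$ and $p\ne2$, the bound
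$$\sup_{\lambda>0}\|S_\lambda^\delta(\Delta)\|_{L^p\to L^p}<\infty\tag{1.1}$$
holds exactly when
$$\delta>\delta_c(p):=\max\{0,\,2|\tfrac12-\tfrac1p|-\tfrac12\}.\tag{1.2}$$
Sufficiency is due to Carleson and Sjölin [CS], and necessity to Herz [H] and Fefferman [F].

**Problem 1.1.** *Are (1.1) and (1.2) equivalent for the Dirichlet or Neumann Laplacian on a polygon?*

On closed smooth surfaces, Sogge proved the equivalence for $\max(p,p')\ge6$ [S2], and for all $p\neq 2$ on the round sphere [S1]. Transference gives it on flat tori, and so on rectangles and the three integrable triangles. For general polygons, Blair, Ford and Marzuola [BFM] established the spectral cluster estimates. By Sogge's argument (see [COSY]), these settle $\max(p,p')\ge6$, but on $L^4$ they reach only the order $1/8$.

Jia, Zhang and Zheng [JZZ] recently obtained the full range on flat cones and infinite sectors, the local models of a polygon. They proposed Problem 1.1 and identified its main difficulty, the long time effect of reflection and diffraction.

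A polygon whose angles are rational multiples of $\pi$ unfolds to a compact *translation surface*. This is a flat surface with cone points whose coordinate changes are translations. It is a *lattice surface* if the derivatives of its orientation-preserving affine automorphisms form a lattice in $SL_2(\mathbb R)$. The polygon is then called a *lattice polygon*. Examples are the regular polygons [V2], the right triangles with an angle $\pi/n$ [V1], the polygons with horizontal and vertical sides of commensurable lengths [GJ], and the L-shaped tables of [Mc].

Our main result is the following.

**Theorem 1.2.** *Let $\Delta$ be the Dirichlet or Neumann Laplacian on a lattice polygon, or the Friedrichs Laplacian on a lattice surface. Let $1\le p\le\infty$, $p\ne2$. Then (1.1) holds if and only if $\delta>\delta_c(p)$.*

The proof also gives an essentially optimal eigenfunction estimate.

**Theorem 1.3.** *For the same operators, every $\epsilon>0$ and every $\lambda\ge1$,*
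$$\|\mathbf 1_{[\lambda^2-1,\lambda^2+1]}(\Delta)\|_{L^2\to L^4}\le C_\epsilon\lambda^\epsilon .$$
*In particular, $\Delta u=\lambda^2u$ implies $\|u\|_4\le C_\epsilon\lambda^\epsilon\|u\|_2$.*

For arbitrary polygons the answer to Problem 1.1 is negative.

**Theorem 1.4.** *Let $s_0,s_1,s_2>0$, and let $\Delta$ be the Dirichlet or Neumann Laplacian on the polygon*
$$[-s_0,0]^2\ \cup\ \big([-s_1,0]\times[0,s_1]\big)\ \cup\ \big([0,s_2]\times[-s_2,0]\big).$$
*If the ratios $s_i/s_j$ are not all rational, then (1.1) implies $\delta\ge\frac18|\frac12-\frac1p|$.*

**Remark 1.5.** This lower bound exceeds $\delta_c(p)$ for $\frac{30}{23}<p<\frac{30}7$, $p\ne2$. When the ratios are rational, Theorem 1.2 applies. So in this family the Euclidean criterion holds precisely for commensurable sides. We do not claim that $\frac18$ is optimal, and we do not know whether the lattice property is necessary in general.

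We comment on related work and on the ideas that we borrow.

- On the square torus, Theorem 1.3 holds without loss (Zygmund [Z]). For non-integrable polygons, the best $L^4$ bound known to us is $\lambda^{1/8}$ [BFM]. Power improvements have been obtained in integrable settings, for instance $\lambda^{1/12+\epsilon}$ in the interior of the disk [Ch].
- The control of $L^4$ norms by mass near geodesics goes back to Bourgain [Bo], Sogge [S3] and Blair–Sogge [BS]. We prove a long time version by the broad–narrow method of Bourgain–Guth [BG]. Our boxes play the role of the wave envelopes of Guth–Wang–Zhang [GWZ].
- Periodic cylinders were used to study eigenfunctions of polygons in [HHM]. Grazing diffraction by a periodic row of corners appears in [BoS, Sh], and threshold anomalies of gratings in [KN]. We need a bound that is uniform in the number of diffractions. It requires a rationality condition on the row, which we deduce from a theorem of Möller [Mö]. The failure of this condition produces Theorem 1.4.

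Section 2 collects facts on the resolvent and on lattice surfaces, and reduces Theorems 1.2 and 1.3 to one inequality. Section 3 proves that inequality from a trace estimate, Proposition 3.1, which is established in Section 4. Section 5 proves Theorem 1.4. The Appendix contains the rationality argument and two standard lemmas.

## 2. The resolvent and lattice surfaces

Fix $0<\epsilon<1/100$, let $\lambda$ be large, and put $\rho=\lambda^\epsilon$. Constants in $\lesssim$ may depend on the surface and on $\epsilon$. We write $A\lessapprox B$ if $A\lesssim\rho^CB$ with an absolute exponent $C$. A quantity is *negligible* if it is $O(\lambda^{-N})$ for every $N$. For $\lambda^{-1/2}\le T\le\lambda$ set
$$w=(T/\lambda)^{1/2},\qquad \zeta=\lambda^2+iw^{-2},\qquad z=\sqrt\zeta,\qquad R=(\Delta-\zeta)^{-1}.$$
Then $\operatorname{Re}z\sim\lambda$ and $\operatorname{Im}z\sim1/T$. On surfaces we always use the Friedrichs extension.

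### 2.1. The kernel of the resolvent

The spectral theorem gives
$$\|R\|_{2\to2}\le w^2,\qquad\|\nabla R\|_{2\to2}\lesssim T.\tag{2.1}$$
Cut off the integral $R=iz^{-1}\int_0^\infty e^{izt}\cos(t\sqrt\Delta)\,dt$ smoothly to $t\le r$, and integrate by parts twice in the remainder. Finite propagation speed gives the following.

**(L)** *If $r\gtrsim\rho T$, then, up to an operator of negligible $H^{-1}\to H^1$ norm, $Rg$ is supported in the $r$-neighbourhood of $\operatorname{supp}g$ and depends only on the geometry there.*

Let $G(d)=\frac1{2\pi}K_0(-izd)$ be the free kernel. On the cone of angle $2\pi m$, $m\in\mathbb N$, take two points with radii $r,r'$ and angular difference $\vartheta$. Sommerfeld's formula (see [CT] and [JZZ, Section 2]) gives the kernel of $R$ as
$$\sum_{j:\,|\vartheta+2\pi mj|\le\pi}G\big(|re^{i\vartheta}-r'|\big)-\frac1{\pi m}\int_0^\infty G(d_t)\,\mathcal A(t,\vartheta)\,dt,\tag{2.2}$$
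where
$$d_t^2=r^2+r'^2+2rr'\cosh t,\qquad \mathcal A(t,\vartheta)=\frac12\sum_\pm\frac{\sin\frac{\pi\pm\vartheta}m}{\cosh\frac tm-\cos\frac{\pi\pm\vartheta}m}.$$
A term with $|\vartheta+2\pi mj|=\pi$ carries the weight $\frac12$, as one sees by averaging the two one-sided limits.

On a compact flat surface with cone points, [BFM] gives
$$\|\mathbf 1_{[s,s+1]}(\sqrt\Delta)\|_{2\to\infty}\lesssim(1+s)^{1/2},\quad\text{and hence}\quad\|w^{-2}R\|_{2\to\infty}\lesssim\lambda^{1/2}\ \text{ for }T\ge1.\tag{2.3}$$

### 2.2. Spines

Let $X$ be a translation surface and $\Sigma$ its set of cone points. On a torus we mark one point. A *saddle connection* is a straight segment meeting $\Sigma$ exactly at its ends. We rotate coordinates so that the direction under discussion is that of the $x$-axis.

A *spine* is a connected finite graph $\Gamma$ of horizontal saddle connections which contains all horizontal rays at its vertices. We also count a closed geodesic with one marked point as a spine. Let $L$ be the total length of $\Gamma$.

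The horizontal lines near $\Gamma$ are closed. Following them just above $\Gamma$ arranges the edges into *top circles*, and following them just below arranges the edges into *bottom circles*. Each edge lies in one circle of each kind. The *shape* of $\Gamma$ is this structure up to dilation. Constants in estimates for a spine may depend on its shape.

Gluing a half-cylinder $\mathcal C\times[0,\infty)$ to each circle $\mathcal C$ produces a complete surface $Y$. On $Y$, let $y$ be the distance to $\Gamma$, and put $Y_H=\{y<H\}$. We write $\|v(y)\|$ for the $L^2$ norm of $v$ on the union of the circles at distance $y$.

We call $\Gamma$ **nonresonant** if, for every closed path $\gamma$ in $\Gamma$, the period $\int_\gamma dx$ is a rational linear combination of the lengths $|\mathcal C|$ of the circles of $\Gamma$.

**Lemma 2.1.** *Let $X$ be a lattice surface with a saddle connection of length $L_0$. In its direction, $X$ decomposes into cylinders of circumference $\sim L_0$ and height $\sim1/L_0$, bounded by spines of length $\sim L_0$. These spines are nonresonant, and their shapes belong to a finite list depending only on $X$.*

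*Proof.* By Veech [V1], every saddle connection direction gives a cylinder decomposition, and these directions form finitely many orbits of the affine group. Affine automorphisms preserve area and ratios of parallel lengths. This gives everything except nonresonance, which is proved in Appendix A.1. ∎

### 2.3. Reduction

Functions on a rational polygon extend to its unfolding by odd or even reflection. These extensions intertwine the Dirichlet or Neumann Laplacian with the Laplacian of the surface. So it is enough to treat a lattice surface $X$.

**Proposition 2.2.** *Let $1\le T\le\lambda$ and $u=w^{-2}Rf$ on $X$. Put $M=\|f\|_\infty$ if $T<\lambda$, and $M=\|f\|_2$ if $T=\lambda$. Then*
$$\|u\|_4^4\lessapprox M^2\|f\|_2^2.$$

*Proof of Theorems 1.2 and 1.3, assuming Proposition 2.2.* The case $T=\lambda$ gives Theorem 1.3. The necessity of (1.2) follows from the Euclidean case by dilation about a regular point, as in [KST]. We prove sufficiency.

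Let $\|f\|_4=1$. Apply the proposition to the parts of $f$ where $|f|\le1$ and where $|f|\sim2^j\le\lambda$. The part where $|f|>\lambda$ has $L^2$ norm at most $1/\lambda$ and is covered by (2.3). Since $\epsilon$ is arbitrary, we obtain
$$\|(\Delta-\lambda^2\mp it)^{-1}\|_{4\to4}\lesssim\lambda^\epsilon/t\tag{2.4}$$
for $1\le t\le\lambda$. The resolvent identity and the $L^2\to L^4$ bound at $t=1$ extend (2.4) to $0<t<1$.

Let $F$ be supported in $[s_0-h,s_0+h]$, where $s_0\geq0$ and $h\le1$, with $|F^{(i)}|\le h^{-i}$ for $i\le2$. Then
$$\|F(\sqrt\Delta)\|_{p\to p}\lesssim(1+s_0)^{\delta_c(p)+\epsilon}.\tag{2.5}$$
For bounded $s_0$ this is trivial. For large $s_0$, the function $F(\sqrt\cdot)$ has an almost analytic extension $\tilde F$ supported in a square of side $O(s_0h)$, with $|\bar\partial\tilde F(\zeta)|\lesssim(s_0h)^{-2}|\operatorname{Im}\zeta|$. The Helffer–Sjöstrand formula and (2.4) give the case $p=4$. The case $p=\infty$ follows from (2.3). Interpolation, also with $p=2$, and duality give the rest.

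Now fix a small $c>0$. A dyadic partition of the Fourier transform gives $(1-s^2)_+^\delta=\sum_{j\ge0}F_j(s)$, with $F_j$ even, $\operatorname{supp}\hat F_j\subset[-c2^j,c2^j]$, and
$$|F_j^{(i)}(s)|\lesssim_{i,N}2^{j(i-\delta)}\big(1+2^j\big||s|-1\big|\big)^{-N}.$$
If $1\le\lambda\le2^j$, cut $F_j(\cdot/\lambda)$ into pieces of width $h=\lambda2^{-j}$ and sum (2.5). This yields
$$\|F_j(\sqrt\Delta/\lambda)\|_{p\to p}\lesssim2^{j(\delta_c(p)+\epsilon-\delta)}.\tag{2.6}$$
If $\lambda>2^j$, put $r=2^j/\lambda$. The operator enlarges supports by at most $cr$. Each ball of radius $3cr$ in $X$, dilated by $1/r$, is isometric to a ball in $X$. Decomposing into such balls reduces (2.6) to the case $\lambda=2^j$. Summation in $j$ proves (1.1), the range $\lambda\le1$ being trivial. ∎

## 3. Proof of Proposition 2.2

We normalize $\|f\|_2=1$, so that $\|u\|_2\le1$ and $M\gtrsim1$. For $g\in L^2(Y_H)$, extended by zero, put
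$$[g]^2=\sup_{|I|=w}\frac1w\int_I\|g(y)\|^2\,dy,$$
where $I$ runs over intervals. The next estimate, proved in Section 4, controls repeated diffraction.

**Proposition 3.1.** *Let $\Gamma$ be a nonresonant spine with $1\lesssim L\le\lambda^2$. Let $1\le T\le\lambda$ and $w\le H\le\lambda^2$. If $v\in H^1(Y_H)$ solves $(\Delta-\zeta)v=w^{-2}g$ weakly in $Y_H$, then*
$$\sup_{y\le H/2}\|v(y)\|\lessapprox J,\qquad\text{where}\quad J:=H^{-1/2}\|v\|_{L^2(Y_H)}+[g].$$

### 3.1. The mass in thin boxes

For a direction $\theta$ and $0<\alpha\le1$, let $d_{\theta,\alpha}$ be the distance on $X$ defined by $dx^2+\alpha^{-2}dy^2$, with the $x$-axis along $\theta$. Areas are always taken in the original metric. Let $s=s(\theta,\alpha)$ be the least $d_{\theta,\alpha}$-length of a saddle connection. It is continuous and nonincreasing in $\alpha$.

A ball of radius less than $s/2$ which is centred on $\Sigma$, or avoids $\Sigma$, is isometric to a ball in a cone or in the plane. Hence $1\lesssim s\lesssim\alpha^{-1/2}$. Every ball of radius $r$ has area $O(\alpha r^2)$, because the last segment of a shortest path starts at the centre or on $\Sigma$. Put
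$$\ell(\theta,\alpha)=\min\{T,s(\theta,\alpha)\}.$$

**Lemma 3.2.** *Let $\ell=\ell(\theta,\alpha)$ and assume $\lambda\ell\alpha^2\ge1$. Every $d_{\theta,\alpha}$-ball $B$ of radius $\ell$ satisfies*
$$\int_B\big(|u|^2+(\ell/T)^2|f|^2\big)\lessapprox\alpha\ell^2M^2.$$

*Proof.* The hypothesis implies $\alpha\gtrsim\lambda^{-2/3}$, and the bound for the $f$ term is immediate.

*Step 1: balls of radius $s$.* Here we use only $\alpha\gtrsim\lambda^{-2/3}$. Take a saddle connection realizing $s$. Its Euclidean length satisfies $L_0\le s\lesssim\lambda^{1/3}$. Let $\gamma$ be a closed geodesic parallel to it. By Lemma 2.1, $\gamma$ lies in $\{y\le H/2\}$ for a nonresonant spine with $Y_H\subset X$, $H\sim1/L_0$ and $H<1$. This spine is either a spine of $X$ or $\gamma$ itself. We claim that
$$\int_\gamma|u|^2\lessapprox L_0M^2.\tag{3.1}$$
If $w\le H$, then $T<\lambda$ and $[f]^2\lesssim L_0M^2$, so Proposition 3.1 applies directly. If $w>H$, write $(\Delta-\lambda^2-iH^{-2})u=H^{-2}g$, where $|g|\le|f|+|u|$. Apply the proposition with $\lambda H^2$ in place of $T$. Now $[g]^2\lesssim1/H$, and (3.1) follows again.

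These geodesics have $d_{\theta,\alpha}$-length $\sim s$. Those meeting a ball $B(P,s)$ therefore fill a set of area $O(\alpha s^2)$. Integrating (3.1) gives
$$\int_{B(P,s)}|u|^2\lessapprox\alpha s^2M^2.\tag{3.2}$$
This proves the lemma if $s\le\rho^2T$.

*Step 2: $s>\rho^2T$.* Now $\ell=T<\lambda$. Choose $\alpha'\in(\alpha,1)$ with $s(\theta,\alpha')=\rho^2T$. Let $P$ be the centre of $B$. If a point of $\Sigma$ is within $d_{\theta,\alpha'}$-distance $10\rho T$ of $P$, take it as origin and set $r=100\rho T$. Otherwise take $P$ as origin and set $r=\rho T$.

Put $H=r\alpha'$, so that $H\ge T\alpha\ge w$. The box $\mathcal B=\{|x|<r,\ |y|<H\}$ about the origin is isometric to a box in a cone of angle $2\pi m$, $m\ge1$. We have $B\subset\frac14\mathcal B$, and (3.2) with $\alpha'$ gives
$$\|u\|_{L^2(\mathcal B)}^2\lessapprox THM^2.$$

Let $Y$ be an $m$-fold cover of $(\mathbb R/4r\mathbb Z)\times\mathbb R$, fully branched over the origin and unbranched elsewhere. Its spine consists of $m$ loops of equal length, so it is nonresonant. Regard $\mathcal B$ as a subset of $Y_H$. Let $\phi(x)$ be a cutoff adapted to $(-r,r)$ and equal to $1$ for $|x|\le r/2$. In $Y_H$,
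$$(\Delta-\zeta)(\phi u)=w^{-2}\phi f+E,\qquad E=\mathbf 1_{\mathcal B}\big(\phi''u-2\partial_x(\phi'u)\big).$$
Let $R_Y$ be the resolvent on $Y$. By (2.1) and duality, $\|R_YE\|_2\lesssim\|u\|_{L^2(\mathcal B)}$. By (L), $R_YE$ is negligible in $L^2(\frac14\mathcal B)$.

Proposition 3.1, applied to $v=\phi u-R_YE$, gives $\|v(y)\|^2\lessapprox TM^2$ for $y\le H/2$. On $B$ the variable $y$ ranges over an interval of length at most $2\alpha T$. Integration in $y$ finishes the proof. ∎

### 3.2. Decomposition in frequency

For $j\ge0$ put
$$\alpha_j=\rho^{-j},\qquad\mu_j=\lambda\alpha_j,\qquad r_j=\rho/\mu_j,\qquad X_j=\{\operatorname{dist}(\cdot,\Sigma)>4r_j\},$$
where dist is the original distance. For each $j\ge1$ fix a partition of unity on $\mathbb S^1$ by bump functions adapted to boundedly overlapping arcs of length $\sim\alpha_j$.

A *cap* $\tau$ of generation $j$ is a choice of one function from each of the first $j$ partitions, with nonzero product $\psi_\tau$. Its $O(\rho)$ *children* $\sigma$ are obtained by choosing one more factor, so $\psi_\tau=\sum_\sigma\psi_\sigma$. Pick $\theta_\tau\in\operatorname{supp}\psi_\tau$ and write
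$$d_\tau=d_{\theta_\tau,\alpha_j},\qquad\ell_\tau=\ell(\theta_\tau,\alpha_j),\qquad N_\tau=\lambda\ell_\tau\alpha_j^2.$$
For a child we have $d_\tau\lesssim d_\sigma\lesssim\rho d_\tau$, and so $\ell_\tau\lesssim\ell_\sigma\lesssim\rho\ell_\tau$.

Build a tree $\mathcal T$ by starting with all caps of generation $1$ and adding the children of $\tau$ whenever $N_\tau>\rho^6$. Every $\tau\in\mathcal T$ has $N_\tau\gtrsim\rho^4$. If its generation is $j$, it follows that
$$\alpha_j\ell_\tau\gtrsim\rho^2r_{j+1},\qquad\mu_j\gtrsim\lambda^{1/3},\qquad j\le1/\epsilon.\tag{3.3}$$

Fix $\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Define
$$m_\tau(\xi)=\psi_\tau\Big(\frac\xi{|\xi|}\Big)\beta\Big(\frac{|\xi|-\lambda}{\mu_j}\Big),\qquad\kappa_\tau=\beta(2|\cdot|/r_j)\,\check m_\tau .$$
Then $m_\tau$ is a bump function adapted to a disc of radius $O(\mu_j)$ about $\lambda\theta_\tau$. The difference $\kappa_\tau-\check m_\tau$ is negligible in every Schwartz seminorm.

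Since $X$ is a translation surface, $u_\tau=\kappa_\tau*u$ and $f_\tau=\kappa_\tau*f$ are defined at distance more than $r_j$ from $\Sigma$. There they satisfy $(\Delta-\zeta)u_\tau=w^{-2}f_\tau$. With the $x$-axis along $\theta_\tau$, set
$$\mathcal E_\tau=|u_\tau|^2+\lambda^{-2}|\partial_xu_\tau|^2+\mu_j^{-2}|\partial_yu_\tau|^2+(\ell_\tau/T)^2|f_\tau|^2$$
at distance more than $2r_j$ from $\Sigma$, and $\mathcal E_\tau=0$ elsewhere. The supports of the $m_\tau$ overlap boundedly. Plancherel's theorem, used on a boundedly overlapping family of flat discs of radius $3r_j/2$, gives
$$\sum_{\tau\in\mathcal T}\int_X\mathcal E_\tau\lesssim1.\tag{3.4}$$

If $\tau$ has children in $\mathcal T$, put $v_\tau=u_\tau-\sum_\sigma u_\sigma$ on $X_{j+1}$. We include here a root of generation $0$, with $u_\tau=u$ and $m_\tau=1$. We claim that
$$\sum_\tau\int_{X_{j+1}}|v_\tau|^4\lessapprox1.\tag{3.5}$$
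Write $m_\tau-\sum m_\sigma=(|\xi|^2-\zeta)b$. The symbol $b$ vanishes for $||\xi|-\lambda|\le\mu_{j+1}$, is smooth at scale $\mu_{j+1}$, and satisfies $\|b\|_2\lessapprox1/\lambda$. Up to a negligible error, $v_\tau=w^{-2}\tilde b*f$, where $\tilde b=\beta(2|\cdot|/r_{j+1})\check b$.

Since $\|\tilde b\|_{4/3}\lesssim r_{j+1}^{1/2}\|b\|_2$ and $w^{-2}\le\lambda$, Young's inequality bounds each integral in (3.5) by $\lessapprox\mu_j^{-2}$. Generation $j$ has $O(\lambda/\mu_j)$ caps, so (3.3) gives (3.5).

### 3.3. The contribution of one cap

Fix $\tau\in\mathcal T$ of generation $j$, and write $\ell=\ell_\tau$. Cover $X$ by $d_\tau$-balls $B$ of two kinds. The first have radius $\ell/10$ and are centred on $\Sigma$. The second have radius $\ell/100$, with centres in a maximal $\ell/100$-separated subset of the complement of the first. The balls $2B$ overlap boundedly, and each $3B$ is isometric to a ball in a cone or in the plane.

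Let $\sigma$ be $\tau$ or one of its children in $\mathcal T$, and put $E_\sigma=\int_{2B}\mathcal E_\sigma$. The kernels defining $\mathcal E_\sigma$ have $L^1$ norm $O(1)$. Hence (3.3) and Lemma 3.2 give
$$E_\sigma\lessapprox\alpha_j\ell^2M^2.\tag{3.6}$$
Call two children *separated* if $|\theta_\sigma-\theta_{\sigma'}|\ge C_0\alpha_{j+1}$, where $C_0$ is a large constant.

**Lemma 3.3.** *Up to negligible errors,*
$$\sup_{B\cap X_j}|u_\tau|^2\lesssim\frac{\mu_j}\ell E_\tau,\qquad\int_{B\cap X_{j+1}}|u_\sigma u_{\sigma'}|^2\lessapprox\frac{E_\sigma E_{\sigma'}}{\alpha_j\ell^2},$$
*where $\sigma,\sigma'$ are separated children of $\tau$.*

*Proof.* Suppose $B$ is centred at a point of $\Sigma$ of angle $2\pi m$. Consider the $4m$ flat half-planes with this point on their boundary whose normal makes an angle $\pi/4$ modulo $\pi/2$ with $\theta_\tau$. In each, let $t>0$ be the distance to the boundary. For $i=j,j+1$, the regions $\{t>2r_i\}$ cover $B\cap X_i$. So we may work in one half-plane. For a ball of the second kind we use a half-plane with such a normal that contains $3B$.

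Let $\chi$ be a cutoff adapted to $2B$ and equal to $1$ on $B$. Let $\sigma$ have generation $i\in\{j,j+1\}$. On $\{t>2r_i\}$ put $v=\chi u_\sigma$ and $F_\sigma=(\Delta-\lambda^2)v$. We have
$$|\chi_x|\lesssim1/\ell,\qquad|\chi_y|\lesssim1/(\alpha_j\ell),\qquad|\Delta\chi|\lesssim\lambda/\ell,\qquad(\Delta-\lambda^2)u_\sigma=\tfrac\lambda T(f_\sigma+iu_\sigma).$$
Therefore $|F_\sigma|\lesssim(\lambda/\ell)\mathcal E_\sigma^{1/2}\mathbf 1_{2B}$, and
$$\lambda^{-1}\int_{2r_i}^\infty\|F_\sigma(t)\|_{L^2(\mathbb R)}\,dt\lesssim(E_\sigma/\ell)^{1/2}.\tag{3.7}$$

Take the Fourier transform parallel to the boundary, with dual variable $\eta$. On the support of $v$, the function $u_\sigma$ agrees with $\check m_\sigma*(\mathbf 1_{3B\cap\{t>0\}}u)$ up to an error that is negligible with all its derivatives. By (3.3), $\chi$ is smooth at scale $\rho/\mu_{j+1}$. Thus $\hat v(t,\eta)$ is negligible in $L^1_\eta$ outside an interval $I_\sigma$ of length $O(\mu_i)$ about the tangential component of $\lambda\theta_\sigma$.

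With a suitable orientation, $I_\sigma\subset[\lambda/2,9\lambda/10]$. For separated children these intervals are at distance $\gtrsim\mu_{j+1}$. As $v$ vanishes for large $t$, for $\eta\in I_\sigma$ we have
$$\hat v(t,\eta)=-\int_t^\infty\frac{\sin((t'-t)\omega)}\omega\hat F_\sigma(t',\eta)\,dt',\qquad\omega=\sqrt{\lambda^2-\eta^2}\sim\lambda .$$
Cauchy–Schwarz in $\eta$ and (3.7) give the first estimate. Minkowski's inequality, Lemma A.1 and (3.7) give the second. ∎

### 3.4. Summation over the tree

We omit negligible errors. By Lemma 3.3 and (3.6),
$$\sup_{X_j}|u_\tau|^2\lessapprox\min\Big\{N_\tau M^2,\ \frac{\mu_j}{\ell_\tau}\int\mathcal E_\tau\Big\}.$$
A terminal cap has $N_\tau\le\rho^6$, so it satisfies
$$\int_{X_j}|u_\tau|^4\lessapprox M^2\int\mathcal E_\tau.\tag{3.8}$$

Suppose $\tau$ is not terminal. The set $X_j\setminus X_{j+1}$ has area $\lessapprox\mu_j^{-2}$. Multiplying the two supremum bounds shows that its contribution to $\int|u_\tau|^4$ is $\lessapprox M^2\int\mathcal E_\tau$. On $X_{j+1}$, comparison with the largest child gives the pointwise inequality
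$$\Big|\sum_\sigma u_\sigma\Big|^4\lesssim\sum_\sigma|u_\sigma|^4+\rho^4\sum_{\sigma,\sigma'\text{ separated}}|u_\sigma u_{\sigma'}|^2.$$
Apply Lemma 3.3 to the last term, bound one factor by (3.6), and sum over $B$. For an absolute $C$ we obtain
$$\int_{X_j}|u_\tau|^4\lesssim\sum_\sigma\int_{X_{j+1}}|u_\sigma|^4+\int_{X_{j+1}}|v_\tau|^4+\rho^CM^2\int\Big(\mathcal E_\tau+\sum_\sigma\mathcal E_\sigma\Big).$$
The first term carries no power of $\rho$, and the depth of the tree is at most $1/\epsilon$. Iteration, with (3.4), (3.5) and (3.8), gives $\int_{X_1}|u|^4\lessapprox M^2$.

Finally, $X\setminus X_1$ has area $\lessapprox\lambda^{-2}$, and $\|u\|_\infty^4\lesssim\lambda^2$ by (2.3). This proves Proposition 2.2. ∎

## 4. Proof of Proposition 3.1

Nonresonance is used only in Section 4.3. Norms without subscript are those of $L^2(\Gamma)$. Let
$$\Lambda(\xi)=\sqrt{\xi^2-\zeta},\qquad-\pi/2<\arg\Lambda<0,\qquad k=(\lambda/L)^{1/2}.$$
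Then $|\Lambda|\ge1/w$ and $2\operatorname{Re}\Lambda\,|\operatorname{Im}\Lambda|=w^{-2}$. Any two numbers $\Lambda,\Lambda'$ in this quadrant satisfy
$$|\Lambda+\Lambda'|\ge\max\{|\Lambda|,|\Lambda'|,|\Lambda-\Lambda'|\}.\tag{4.1}$$

Fourier series on the top and on the bottom circles define two self-adjoint realizations $D_\pm$ of $-i\partial_x$ on $L^2(\Gamma)$. Put
$$\Lambda_\pm=\Lambda(D_\pm),\qquad\mathcal N=\Lambda_++\Lambda_-,\qquad Q(h)=\sum_\pm\big\||\Lambda_\pm|^{1/2}h\big\|^2.$$
The space $\mathcal H=\{Q<\infty\}$ consists of the traces of $H^1(Y)$, and $\mathcal N$ is understood as a form on $\mathcal H$. Since $\Lambda$ stays in one quadrant,
$$|\langle\mathcal Nh,h\rangle|\ge Q(h)/\sqrt2,\qquad Q(h)\ge w^{-1}\|h\|^2.\tag{4.2}$$
In particular $\mathcal N:\mathcal H\to\mathcal H'$ is invertible. For data on the top or bottom circles, write $\|a_\pm\|_*=\|(1+|D_\pm|/\lambda)a_\pm\|$.

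### 4.1. The equation on the spine

**Lemma 4.1.** *Let $v$ be as in Proposition 3.1, with $\Gamma$ any spine, and let $h=v|_\Gamma$. For $y\le H/2$, on the top and bottom cylinders respectively,*
$$v(y)=v_\pm(y)+e^{-y\Lambda_\pm}(h-a_\pm),\qquad\text{where}\quad\sup_y\|v_\pm(y)\|+\|a_\pm\|_*\lessapprox J.$$
*Moreover,*
$$\mathcal Nh=2\Lambda_+a_++2\Lambda_-a_-.\tag{4.3}$$

*Proof.* Let $\chi(y)$ be adapted to $[0,H)$ and equal to $1$ on $[0,H/2]$. Then $(\Delta-\zeta)(\chi v)=F$, where $F=w^{-2}\chi g+\chi''v-2\partial_y(\chi'v)$. Define
$$v_\pm(y)=\int_0^H(2\Lambda_\pm)^{-1}e^{-|y-y'|\Lambda_\pm}F(y')\,dy',\qquad a_\pm=v_\pm(0).$$
Solving the ordinary differential equation for each Fourier coefficient gives the formula for $v$. Testing the equation against the function equal to $e^{-y\Lambda_\pm^*}\psi$ on the two sides, with $\psi\in\mathcal H$, gives (4.3).

Uniformly in $\xi$ and $t\ge0$,
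$$(1+|\xi|/\lambda)\,w^{-2}|\Lambda|^{-1}e^{-t\operatorname{Re}\Lambda}\lesssim(w+t)^{-1}.$$
For $|\xi|\le3\lambda$ this follows from $w^{-2}/|\Lambda|\le\min\{1/w,2\operatorname{Re}\Lambda\}$. For larger $|\xi|$ it follows from $\operatorname{Re}\Lambda\sim|\xi|$ and $\lambda w\ge1$. So $g$ contributes at most a constant times
$$\int_0^H\frac{\|g(y')\|}{w+|y-y'|}\,dy'\lessapprox[g].$$
After an integration by parts, the other two terms have kernels $O(H^{-1}e^{-|y-y'|\operatorname{Re}\Lambda})$ supported in $y'\ge H/2$, because $|\Lambda|H\ge1$. They contribute $O(H^{-1/2}\|v\|_{L^2(Y_H)})$. At $y=0$ the exponential absorbs the weight $1+|\xi|/\lambda$. ∎

It remains to show that (4.3) implies $\|h\|\lessapprox J$.

### 4.2. The contribution of a single diffraction

**Lemma 4.2.** *For any spine, if $\lambda^{-1/2}\le T\le\min\{\lambda,L/\rho\}$, then $\|\mathcal N^{-1}\Lambda_\pm a_\pm\|\lessapprox\|a_\pm\|_*$.*

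*Proof.* We first show that
$$\mathcal N^{-1}=\tfrac14(\Lambda_+^{-1}+\Lambda_-^{-1})+\mathcal D,\qquad\|\mathcal D\|_{L^2\to L^2}\lessapprox1/\lambda.\tag{4.4}$$
The function $\mathcal N^{-1}g$ is the trace on $\Gamma$ of $R(g\,\delta_\Gamma)$. The operators $\frac12\Lambda_\pm^{-1}$ have the same description on the full cylinders $\mathcal C\times\mathbb R$. Cut $\Gamma$ into $O(1)$ pieces of length $cL$, with $c$ small. By (L) and the trace theorem, it suffices to prove (4.4) for the $2m$ horizontal rays of a cone of angle $2\pi m$, $m\ge1$.

There $\Lambda_\pm^{-1}$ has kernel $2G(|x-x'|)$ on the boundary line of each half-plane. Because of the weights $\frac12$, the sum in (2.2) is exactly the kernel of $\frac14(\Lambda_+^{-1}+\Lambda_-^{-1})$. Hence $\mathcal D$ is given by the integral in (2.2), with $\vartheta\in\pi\mathbb Z$. For these angles, $\mathcal A$ and $\partial_t\mathcal A$ are bounded and decay exponentially.

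The formula $K_0(Z)=e^{-Z}\int_0^\infty e^{-t}(t(t+2Z))^{-1/2}dt$ shows that $G(d)=e^{id\operatorname{Re}z}G_1(d)$, with
$$|G_1(d)|+\int_d^\infty|G_1'|\lesssim(\lambda d)^{-1/2}e^{-cd/T}.$$
Also $d_t$ increases from $r+r'$, and
$$\partial_t^2d_t\ge\frac{rr'\cosh t}{2d_t}\ge\frac{rr'}{2(r+r')}.$$
The trivial bound and Lemma A.2 give
$$|\mathcal D(r,r')|\lesssim\min\big\{(\lambda(r+r'))^{-1/2},(\lambda^2rr')^{-1/2}\big\}e^{-c(r+r')/T}\lesssim(\lambda^2rr')^{-1/2+\epsilon}e^{-c(r+r')/T}.$$
The Hilbert–Schmidt norm is $O(\lambda^{-1}(\lambda T)^{2\epsilon})$, which proves (4.4).

By symmetry we treat the sign $+$. Since $\|\Lambda_+a\|\lesssim\lambda\|a\|_*$, it remains to bound $\Lambda_-^{-1}\Lambda_+-1$. Take normalized exponentials of frequency $\xi'$ on a top circle and $\xi$ on a bottom circle. Their inner product is $O((L|\xi-\xi'|)^{-1})$. The corresponding matrix entry is this inner product times $\Lambda(\xi')/\Lambda(\xi)-1$. By (4.1), its size is
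$$\lesssim\frac{|\xi|+|\xi'|}{L|\Lambda(\xi)|\max\{|\Lambda(\xi)|,|\Lambda(\xi')|\}}\lesssim\frac{\lambda+|\xi'|}{L|\Lambda(\xi)||\Lambda(\xi')|}.$$
We used $|\xi|\lesssim\lambda+|\Lambda(\xi)|$ and $|\Lambda(\xi')|\lesssim\lambda+|\xi'|$. Summing over the frequencies of all circles, the Hilbert–Schmidt norm from $\|\cdot\|_*$ to $L^2$ is
$$\lesssim\frac\lambda L\sum_\xi|\xi^2-\zeta|^{-1}\lesssim\frac TL+\log\lambda\lessapprox1.\qquad∎$$

**Lemma 4.3.** *For any spine, the solution of (4.3) can be written $h=h_1+h_2$, with*
$$\|h_1\|\lessapprox J,\qquad Q(h_2)\lessapprox kJ\|h_2\|.$$

*Proof.* If $T\le L/\rho$, take $h_2=0$. Otherwise let $\tilde\Lambda$ and $\tilde{\mathcal N}$ correspond to $\tilde T=L/\rho$, and put $h_1=\tilde{\mathcal N}^{-1}\mathcal Nh$. Since $|\Lambda|\le|\tilde\Lambda|$, Lemma 4.2 with data $\tilde\Lambda_\pm^{-1}\Lambda_\pm a_\pm$ gives $\|h_1\|\lessapprox J$.

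By (4.1), $|\Lambda-\tilde\Lambda|^2\le\lambda/\tilde T=\rho k^2$. So $\mathcal Nh_2=(\tilde{\mathcal N}-\mathcal N)h_1$ has norm $\lessapprox kJ$. Now use (4.2). ∎

### 4.3. The contribution of the grazing modes

The form $Q$ controls $k\|h\|^2$ except on the two frequencies of each circle that are closest to $\pm\lambda$. Nonresonance is what allows us to handle these.

**Lemma 4.4.** *If $\Gamma$ is nonresonant, there is a space $V\subset\operatorname{dom}D_+\cap\operatorname{dom}D_-$, of dimension $0$ or $2$, such that*
$$k\operatorname{dist}(h,V)^2\lesssim Q(h)\quad(h\in\mathcal H),\qquad\|\psi\|\,\|\Lambda_\pm\psi\|\lesssim Q(\psi)\quad(\psi\in V).$$

*Proof.* Write $|t|_{\mathbb T}=\operatorname{dist}(t,2\pi\mathbb Z)$. Fix a spanning tree of $\Gamma$. Each remaining edge closes a cycle $\gamma$. Put
$$b_{\mathcal C}=\big|\lambda|\mathcal C|\big|_{\mathbb T},\qquad b=\max_{\mathcal C}b_{\mathcal C},\qquad\eta=\max_\gamma\Big|\lambda\int_\gamma dx\Big|_{\mathbb T}.$$
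For some integer $q\ge1$, each $q\int_\gamma dx$ is an integer combination of the $|\mathcal C|$. Both $q$ and the coefficients depend only on the shape.

If $\eta>\pi/q$, let $V=0$. If $\eta\le\pi/q$, then
$$q\eta=\max_\gamma\Big|q\lambda\int_\gamma dx\Big|_{\mathbb T}\lesssim b.\tag{4.5}$$
In this case choose a continuous unimodular function $\varphi$ on $\Gamma$ that is an exponential on each edge. We take its frequency to be $\lambda$ on the tree and $\lambda+O(\eta/L)$ on the other edges. Let $V=\operatorname{span}(\varphi,\bar\varphi)$.

*The second estimate.* By Cauchy–Schwarz and (4.5),
$$\|\Lambda_\pm\varphi\|^2\le\|(D_\pm-\lambda)\varphi\|\,\|(D_\pm+\lambda)\varphi\|+w^{-2}\|\varphi\|^2\lesssim(k^2b+w^{-2})\|\varphi\|^2.$$
The same holds for $\bar\varphi$. As $\lambda L\gg1$, these two functions are almost orthogonal on each edge. So the bound holds throughout $V$, and every $\psi\in V$ has a fixed proportion of its mass on each edge. On a circle with $b_{\mathcal C}=b$, all frequencies satisfy $|\Lambda|^2\gtrsim k^2b+w^{-2}$. Hence $Q(\psi)\gtrsim(k^2b+w^{-2})^{1/2}\|\psi\|^2$, and the estimate follows.

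*The first estimate.* Normalize $Q(h)=kL$. Let $\xi_{\mathcal C}$ be a frequency of $\mathcal C$ closest to $\lambda$. Then $|\Lambda(\xi_{\mathcal C})|\gtrsim kb_{\mathcal C}^{1/2}$, and $|\Lambda(\xi)|\gtrsim k$ for $\xi\ne\pm\xi_{\mathcal C}$. Thus on $\mathcal C$,
$$h=A_{\mathcal C}e^{i\xi_{\mathcal C}x}+B_{\mathcal C}e^{-i\xi_{\mathcal C}x}+O_{L^2}(L^{1/2}),\qquad b_{\mathcal C}(|A_{\mathcal C}|+|B_{\mathcal C}|)\lesssim1.$$
Call the first term the *forward part*. On any edge it is within $O(1)$, uniformly, of a multiple of $e^{i\lambda x}$. The second term is likewise close to a multiple of $e^{-i\lambda x}$. By almost orthogonality, the forward parts of the two circles containing an edge agree on that edge up to $O(1)$.

Around a vertex $P$, any two consecutive horizontal rays are joined by a circle. So all values of forward parts at $P$ equal one number $\Phi(P)$, up to $O(1)$. For an edge of length $l$ running from $P$ to $P'$ in the direction of increasing $x$,
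$$\Phi(P')=e^{i\lambda l}\Phi(P)+O(1).$$
Following the cycles $\gamma$, and using connectedness, we get $\eta|\Phi(P)|\lesssim1$ for all $P$.

If $V=0$, all forward parts are therefore $O(1)$. Otherwise they agree with a single multiple of $\varphi$, up to $O(1+\eta\max|\Phi|)=O(1)$. The same argument applies to the second terms, with $\bar\varphi$. Hence $\operatorname{dist}(h,V)\lesssim L^{1/2}$. ∎

*Proof of Proposition 3.1.* Write $h=\psi+h^\perp$, with $\psi\in V$ and $h^\perp\perp V$. By (4.2) and (4.3),
$$Q(\psi)\lesssim|\langle\mathcal N\psi,\psi\rangle|=\Big|\sum_\pm\langle2a_\pm-h^\perp,\Lambda_\pm^*\psi\rangle\Big|.$$
The second estimate of Lemma 4.4 gives $\|\psi\|\lessapprox J+\|h^\perp\|$. The first estimate and Lemma 4.3 give
$$\|h^\perp\|\le\|h_1\|+\operatorname{dist}(h_2,V)\lessapprox J+(J\|h\|)^{1/2}.$$
Thus $\|h\|\lessapprox J+(J\|h\|)^{1/2}$, and so $\|h\|\lessapprox J$. Lemma 4.1 completes the proof. ∎

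## 5. Proof of Theorem 1.4

We find a spine that violates nonresonance. It turns a narrow grazing beam into a much wider one, which increases the $L^p$ norm for $p<2$.

By duality we may assume $1\le p<2$. Suppose (1.1) holds. The identity
$$(s-\zeta)^{-1}=(\delta+1)\int_0^\infty(1-s/t)_+^\delta\,t^\delta(t-\zeta)^{-\delta-2}\,dt$$
shows that, on the polygon,
$$\|w^{-2}R\|_{p\to p}\lesssim(\lambda w)^{2\delta}.\tag{5.1}$$

### 5.1. The spine and the parameters

The unfolding $X$ consists of four copies of the polygon. They are permuted by a group $\{1,\iota,\sigma,\sigma\iota\}$, where $\iota$ has derivative $-1$ and $\sigma,\sigma\iota$ are reflections. The origin becomes one cone point of angle $6\pi$, about which $\iota$ is the rotation by $3\pi$.

The diagonals of the squares that start at the origin end at right-angled corners, which become regular fixed points of $\iota$. So the diagonals lift to three loops in each diagonal direction, of lengths $2\sqrt2s_i$, each reversed by $\iota$. Call one of these directions horizontal, and let $\Gamma$ be the union of its three loops. The other spine $\sigma\Gamma$ is vertical.

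The loop $\Gamma_i$ leaving the vertex at angle $2\pi i$, $i=0,1,2$, returns at angle $2\pi i+3\pi$. Hence there is one top circle, $\Gamma_0\Gamma_1\Gamma_2$, and one bottom circle, $\Gamma_0\Gamma_2\Gamma_1$. Let $l_i=|\Gamma_i|$, and scale so that $L=l_0+l_1+l_2=2\pi$. Fix $H>0$ with $Y_H\subset X$. Let $x_\pm$ be the coordinates on the two circles, starting at the beginning of $\Gamma_0$. On $\Gamma_i$ we have
$$x_-=x_++t_i,\qquad(t_0,t_1,t_2)=(0,l_2,-l_1).$$

We take $\lambda=n\in\mathbb N$ and put $\eta=\eta(n)=\max_i|nl_i|_{\mathbb T}$. By hypothesis $\eta(n)>0$. Fix $b\in(\frac13,\frac12)$ and put $c=\frac14-\frac b2$. There are arbitrarily large $n$ with $\eta(n)\sim n^{-c}$. Indeed, Dirichlet's theorem gives arbitrarily large $q$ with $\eta(q)\lesssim q^{-1/2}$. We have $\eta(jq)=j\eta(q)$ as long as the right side is at most $\pi$. Take $n=jq$ for the first $j$ with $j\eta(q)\ge(jq)^{-c}$.

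For such $n$, define $w$ by
$$kw\eta^2=\nu^2,$$
where $\nu$ is a small constant chosen below. Then $w\sim n^{-b}$, $kw\to\infty$, and $1\le T\le n$.

Let $e_\pm=e^{inx_\pm}$. Let $f_0$ be the $\iota$-invariant function supported in $\{y<w\}$ that equals $e_+$ on the top part. On the bottom part it equals $\omega\bar e_-$, with $|\omega|=1$.

### 5.2. The model solution

Let $u_0=w^{-2}Rf_0$ on $Y$, and $h=u_0|_\Gamma$. Note that $\Lambda(\pm n)=e^{-i\pi/4}/w$. As in Lemma 4.1,
$$\mathcal Nh=c_0w^{-1}(e_++\omega\bar e_-),\qquad c_0=\int_0^1\exp(-e^{-i\pi/4}t)\,dt\ne0.\tag{5.2}$$

**Lemma 5.1.** *If $\nu$ is small, there is an integer $j\ge1$ such that, along a subsequence and on one of the two circles, $|\hat h(n-j)|\gtrsim\eta$.*

*Proof.* By (4.2) and (5.2), $Q(h)\lesssim1/w$. Decompose $h$ orthogonally on each circle:
$$h=A_\pm e_\pm+B_\pm\bar e_\pm+h_\pm,\qquad\|h_\pm\|\lesssim(kw)^{-1/2}=\eta/\nu.$$

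Let $\varphi$ be continuous on $\Gamma$, equal to $1$ at the vertex, and an exponential of frequency $n+O(\eta)$ on each loop. Then $\|\varphi-e_\pm\|+\|(D_\pm-n)\varphi\|\lesssim\eta$. Since $|\Lambda(\xi)|\lesssim k(1+|\xi-n|)$, it follows that
$$\big\||\Lambda_\pm|^{1/2}(\varphi-e_\pm)\big\|\lesssim k^{1/2}\eta.$$
Pairing (5.2) with $w\varphi$ gives $e^{-i\pi/4}(A_++A_-)=c_0+O(\nu+\eta)$. Fix $\nu$ so small that $|A_++A_-|\ge|c_0|/2$ for large $n$.

On $\Gamma_m$, for $m=0,1,2$, comparison of the two decompositions gives
$$(A_+-A_-e^{int_m})+(B_+-B_-e^{-int_m})\bar e_+^{\,2}=e^{int_m}\bar e_-h_--\bar e_+h_+.\tag{5.3}$$
The functions $1$ and $\bar e_+^{\,2}$ are almost orthogonal there, so both coefficients are $O(\eta)$. In particular $|A_-|\gtrsim1$.

Pass to a subsequence on which $\eta^{-1}(A_+-A_-e^{int_m})\to\gamma_m$, and on which $\eta^{-1}\bar e_\pm h_\pm$ converges weakly to some $g_\pm\in L^2(\mathbb R/2\pi\mathbb Z)$. Both limits $g_\pm$ have mean zero. Since $t_0=0$ and $\max_m|e^{int_m}-1|\sim\eta$, the $\gamma_m$ are not all equal. The weak limit of (5.3), divided by $\eta$, is
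$$g_-(x+t_m)-g_+(x)-\gamma_m=0\quad\text{on }\Gamma_m.$$
Suppose neither of $g_\pm$ has a nonzero Fourier coefficient of negative index. Then the left side, as a function on the circle, belongs to the Hardy space and vanishes on an interval. So it vanishes identically. Taking means gives $\gamma_m=0$ for all $m$, a contradiction. Thus $\hat g_+(-j)\ne0$ or $\hat g_-(-j)\ne0$ for some $j\ge1$, which is the claim. ∎

For $\xi=n-j$ we have $|\operatorname{Im}\Lambda(\xi)|\gtrsim k$, and so $\operatorname{Re}\Lambda(\xi)\lesssim(kw^2)^{-1}$. The source $f_0$ has no component at this frequency. On the corresponding cylinder, therefore,
$$|\hat u_0(\xi,y)|=|e^{-y\Lambda(\xi)}\hat h(\xi)|\gtrsim\eta\qquad\text{for }0\le y\le kw^2.\tag{5.4}$$
Note that $kw^2\to0$.

### 5.3. Return to the polygon

On $X$ let $f=f_0\pm f_0\circ\sigma$, with the minus sign in the Dirichlet case. This is the reflected extension of a function on the polygon, and $\|f\|_p\lesssim w^{1/p}$. Let $u=w^{-2}Rf$ on $X$.

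On $Y_H$, the difference $v=u-u_0$ solves $(\Delta-\zeta)v=w^{-2}g$, with $g=\pm f_0\circ\sigma$. Each horizontal circle meets the support of $g$ in a set of length $O(w)$. Together with (2.1), this gives $J\lesssim w^{1/2}$.

Apply Lemmas 4.1 and 4.3 to $v$. As $\|h_2\|^2\le wQ(h_2)$, we obtain $Q(h_2)\lessapprox k^2wJ^2$. Since $|\Lambda(\xi)|\gtrsim k$, for $y\le H/2$ we get
$$|\hat v(\xi,y)|\lessapprox J+(kw)^{1/2}J\lesssim k^{1/2}w\sim\eta\,n^{(1-3b)/2}.$$
Because $b>1/3$, the left side is $o(\eta)$ if $\epsilon$ is small enough. So (5.4) also holds for $u$, and
$$\frac{\|u\|_p}{\|f\|_p}\gtrsim\eta\,\frac{(kw^2)^{1/p}}{w^{1/p}}\sim(kw)^{\frac1p-\frac12}.$$
Comparison with (5.1) gives $(2-2b)\delta\ge(\frac12-b)(\frac1p-\frac12)$. Letting $b\downarrow\frac13$ proves Theorem 1.4. ∎

## Appendix A

### A.1. Spines of lattice surfaces are nonresonant

The case of a torus is trivial. In higher genus we use the following result.

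**Theorem** (Möller [Mö, Proposition 2.4]). *On a lattice surface $X$, the plane spanned by $[dx]$ and $[dy]$ in $H^1(X)$ is defined over a number field. The sum of its distinct Galois conjugates is direct, is defined over $\mathbb Q$, and is a sub-Hodge structure.*

Let $W\subset H^1(X,\mathbb R)$ be the real space so obtained. It is invariant under the Hodge star. Let $X_t$ be $X$ stretched vertically by $t\ge1$. This is a lattice surface with the same $W$, so $W$ is invariant under the star of every $X_t$.

Suppose $X$ is decomposed into horizontal cylinders, and let $\Gamma$ be one of the spines. Let $Z$ be the span of the Poincaré duals of the core curves. It is defined over $\mathbb Q$, and its elements vanish on core curves and on cycles in $\Gamma$. It is isotropic, so $Z\perp*Z$ for the Hodge inner product of each $X_t$.

Since $[dy]\in Z$, each conjugate plane meets $Z\otimes\mathbb C$ nontrivially. Thus $\dim(W\cap Z)\ge\frac12\dim W$, and on each $X_t$
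$$W=(W\cap Z)\oplus*(W\cap Z).$$

Let $\Pi:\mathbb R\to\mathbb Q$ be any $\mathbb Q$-linear map that vanishes on the lengths of the circles of $\Gamma$. Define a cohomology class by $\mathbf c(\gamma)=\Pi(\int_\gamma dx)$. It suffices to show that $\mathbf c$ vanishes on cycles in $\Gamma$.

Since $W$ is rational and contains $[dx]$, it contains $\mathbf c$. Write $\mathbf c=\beta_t'+*\beta_t$, where $\beta_t,\beta'_t$ are harmonic forms on $X_t$ with classes in $Z$. Orthogonality, and comparison with a fixed representative of $\mathbf c$, give
$$\|\beta_t\|_{L^2(X_t)}\lesssim t^{1/2}.$$

Let $U_t$ be the $c_1t$-neighbourhood of $\Gamma$ in $X_t$, where $c_1$ is one third of the least cylinder height of $X$. It retracts onto $\Gamma$, so $\beta_t=d\phi_t$ there.

On each cylinder adjacent to $\Gamma$, both $\beta_t$ and $*\beta_t$ have zero period. The holomorphic form $\beta_t+i{*\beta_t}$ therefore has no constant Fourier mode on that cylinder. Hence it is $O(e^{-c_2t})$ on $\partial U_t$, for some $c_2>0$. The zero periods also allow us to subtract a constant from $\phi_t$ on each boundary circle. It follows that
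$$\int_{U_t}|\beta_t|^2=\int_{\partial U_t}\phi_t\,{*\beta_t}\longrightarrow0\qquad(t\to\infty).$$
For large $t$, $U_t$ contains an isometric copy of the fixed surface $Y_1$. So the periods of the harmonic forms $*\beta_t$ over any cycle $\gamma$ of $\Gamma$ tend to zero. These periods all equal $\mathbf c(\gamma)$, which must therefore vanish. ∎

### A.2. Two standard lemmas

**Lemma A.1.** *Let $\omega(\eta)=\sqrt{\lambda^2-\eta^2}$. Suppose $\hat g_1,\hat g_2$ are supported in subintervals of $[\lambda/2,9\lambda/10]$ at distance at least $\lambda\alpha$. For any choice of the two signs,*
$$\big\|e^{\pm it\omega(D)}g_1\cdot e^{\pm it\omega(D)}g_2\big\|_{L^2(\mathbb R^2)}\lesssim\alpha^{-1/2}\|g_1\|_2\|g_2\|_2.$$

*Proof.* On the product of the two intervals, the map $(\eta_1,\eta_2)\mapsto(\eta_1+\eta_2,\ \omega(\eta_1)\pm\omega(\eta_2))$ has Jacobian of size $\gtrsim\alpha$. It is injective, because its second component is strictly monotone when the first is fixed. Change variables and apply Plancherel's theorem. ∎

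**Lemma A.2** (van der Corput; [St, Chapter VIII]). *If $\Phi$ is real and smooth, with $\Phi''\ge\mu>0$ on an interval $I$, then*
$$\Big|\int_Ie^{i\Phi}a\Big|\le C\mu^{-1/2}\Big(\sup_I|a|+\int_I|a'|\Big).$$
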